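\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title[Inviscid Limits for Weak Alfv\'en Turbulence]
{Inviscid Limits for the Forced Kinetic Equation of Weak Alfv\'en Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kolmogorov--Zakharov law for steady states of the forced kinetic equation of
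balanced weak Alfv\'en turbulence. Throughout the inertial range, and in every direction, each
steady state lies between two constant multiples of $\eps^{1/2}|k|^{-3}$, uniformly in the viscosity.
Neither smallness nor rotational symmetry is assumed. It follows that the dissipation anomaly holds
and that inviscid limits carry a constant energy flux. The proof combines the stationary flux identity
with a bracket estimate and a logarithmic inequality, which together prevent the spectrum from
concentrating on a line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The central prediction of wave turbulence is that a system of weakly interacting waves, forced at one
scale and damped at a distant one, settles on a Kolmogorov--Zakharov (KZ) spectrum \cite{ZLF}.
These spectra are found as exact isotropic power law solutions of a kinetic equation with neither
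forcing nor damping. Whether the forced and damped equation selects them is a separate question.
The rigorous results on it that we know of assume isotropy, an assumption which actual
forcing mechanisms have no reason to satisfy.

We answer this question, up to multiplicative constants and without isotropy, for the kinetic equation of weak
magnetohydrodynamic turbulence derived by Galtier, Nazarenko, Newell and Pouquet
\cite{GNNP00,GNNP02}. In the balanced case the steady energy density $e(k)=e(-k)\geq0$,
$k\in\RR^2$, solves
\begin{align}
 \nu|k|^2e-L[e]e=S,\qquad
 L[a]f(k):=\int_{\RR^2}M(k,p)\,a(k-p)\,\big(f(p)-f(k)\big)\,dp,
 \label{eq:main}
\end{align}
where $\nu>0$ is the viscosity and
\begin{align}
 M(k,p)=\frac{(k\cdot p)^2\,(k\times p)^2}{|k|^2\,|p|^2\,|k-p|^2}.
 \label{eq:M}
\end{align}
The source $S$ is any even, bounded, nonnegative function whose support is a nonempty compact subset of
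$\RR^2\setminus\{0\}$. The injection rate, the forcing wavenumber and the dissipation wavenumber are
\begin{align*}
 \eps=\int S\,dk>0,\qquad k_f=\max\{|k|:k\in\supp S\},\qquad k_d=\eps^{1/2}/\nu .
\end{align*}
Our results are as follows.
\begin{enumerate}
\renewcommand{\labelenumi}{(\Roman{enumi})}
\item Steady states exist for every $\nu>0$ (Proposition~\ref{prop:exist}), and {\em all of them obey a
bound which is independent of the viscosity} when $k_d\geq k_f$ (Proposition~\ref{prop:uniform}).
\item In Theorem~\ref{thm:KZ} we show that {\em every steady state has the KZ spectrum}:
\begin{align}
 c\,\eps^{1/2}|k|^{-3}\leq e(k)\leq C\,\eps^{1/2}|k|^{-3}
 \qquad\mbox{for a.e. $k$ with } k_f\leq|k|\leq c\,k_d .
 \label{eq:intro:KZ}
\end{align}
The constants depend only on the shape of $S$. Thus the one-dimensional energy spectrum is
comparable to $\eps^{1/2}|k|^{-2}$, and the cascade fills all directions, however narrow the source is.
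\item In Theorem~\ref{thm:anomaly} we establish the {\em dissipation anomaly}: the total energy stays
comparable to $\eps^{1/2}/k_f$ as $\nu\to0$, while the dissipation equals $\eps$. Along subsequences the
steady states converge to solutions of the inviscid equation, which have {\em constant energy flux} $\eps$ and
satisfy \eqref{eq:intro:KZ} for all $|k|\geq k_f$.
\end{enumerate}
To our knowledge these are the first rigorous results on the forced cascade for \eqref{eq:main}, and the
first proof of a KZ law for a forced wave kinetic equation without isotropy.

Section~\ref{sec:phys} describes the physical problem, earlier work and the origin of the method.
Section~\ref{sec:setting} sets up the equation and constructs steady states. The uniform bound, which is
the main step, occupies Section~\ref{sec:uniform}. We upgrade it to \eqref{eq:intro:KZ} in
Section~\ref{sec:KZ} and pass to the inviscid limit in Section~\ref{sec:anomaly}.

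\section{Physical Motivation}
\label{sec:phys}

\subsection{Weak Alfv\'en Turbulence and the Energy Flux}

An incompressible conducting fluid in a strong uniform magnetic field carries two families of Alfv\'en waves,
which travel in opposite directions along the field. Each family is scattered by the other, and resonant
interactions preserve the parallel wavenumber $k_\parallel$. With $k$ the perpendicular wave vector, and
in suitable units, the kinetic equation for the two spectra reads \cite{GNNP00,GNNP02,BP09}
\begin{align*}
 \partial_te^\pm(k,k_\parallel)=L[e^\mp(\cdot,0)]\,e^\pm(\cdot,k_\parallel)(k)-\nu|k|^2e^\pm+S^\pm .
\end{align*}
The turbulence is called {\em balanced} when $e^+=e^-$. If $S^\pm=S(k)g(k_\parallel)$ with $g(0)=1$, every
solution of \eqref{eq:main} gives the balanced steady state $e^\pm=e(k)g(k_\parallel)$. We take this
equation as our starting point. See \cite{BP09,SNY12} for discussions of the hypotheses at $k_\parallel=0$
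on which its derivation rests.

The energy flux out of the disc $B_R=\{|k|<R\}$ is
\begin{align}
 \Pi_R(e):=-\int_{B_R}L[e]e\,dk=\iint_{|k|<R<|p|}M(k,p)\,e(k-p)\big(e(k)-e(p)\big)\,dp\,dk .
 \label{eq:flux}
\end{align}
Dimensionally $\Pi_R\sim R^6e^2$, so a constant flux $\eps$ suggests $e\sim\eps^{1/2}|k|^{-3}$. This
scaling was proposed in \cite{NB97,GS97}. It was identified in \cite{GNNP00} as an exact axisymmetric solution of the
unforced inviscid equation.

\subsection{Towards the Kolmogorov--Zakharov Law}

For a forced and damped kinetic equation the KZ theory makes three assertions.
\begin{itemize}
\item[(i)] Steady states exist, and their amplitude stays bounded as the damping vanishes.
\item[(ii)] The limiting states carry the whole injected flux through the inertial range.
\item[(iii)] Their spectrum is the KZ power law.
\end{itemize}
The closest rigorous work concerns the isotropic kinetic equation of the cubic Schr\"odinger equation.
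Collot, Dietert and Germain \cite{CDG} formulated the existence of forced KZ states as a ``static ideal
scenario''. Building on \cite{EMV}, they constructed steady states for sources which are small
relative to a background KZ solution. The global stability of the KZ spectrum of that isotropic equation is
studied by Wang \cite{Wang}, and the long-time behavior of isotropic three-wave equations by Staffilani and Tran
\cite{ST}. For coagulation equations, where the size variable is one-dimensional, forced constant flux
solutions with two-sided averaged bounds were constructed in \cite{FLNV}. Without isotropy, Dymov and Kuksin
\cite{DK} obtain steady states when the nonlinearity is a small perturbation of the damping, a regime
with no inertial range.

Our method comes from the work of Friedlander, Glatt-Holtz and Vicol \cite{FGV} on a stochastic dyadic
model. There, stationarity and positivity bound the mean flux uniformly in the viscosity. The flux is a
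product of neighboring amplitudes, so it does not bound any one of them. The missing information is
recovered from further stationary identities, one of which is obtained by dividing the equation by the
unknown. The same difficulty arises here in geometric form. Since $M$ vanishes on collinear triads, a
spectrum concentrated near a line through the origin can be very large and still carry little flux. We
exclude such spectra in three steps.
\begin{itemize}
\item The flux identity shows that every scale contains some energy transversal to any given line.
\item Scattering by these transversal modes smooths the spectrum. Its rate degenerates on certain
lines, and we recover the lost direction by a commutator of two jumps. This is a discrete form of the
H\"ormander brackets \cite{Hor} which \cite{FGV} use to prove ergodicity.
\item A sequence of large steady states must then collapse onto a line. Dividing the equation by $e$ shows
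that this is impossible, because such a spectrum is unstable to modes off the line.
\end{itemize}
We also borrow some standard devices: Stampacchia's truncations \cite{Sta}, Moser's logarithmic test
function \cite{Mos}, the Fourier approach to smoothing by jumps of \cite{ADVW}, and the nonlocal maximum
principle argument of Silvestre \cite{Sil}.

\section{Mathematical Setting and Preliminaries}
\label{sec:setting}

\subsection{Functional Setting}

Write $q=k-p$, let $\theta$ be the angle between $k$ and $p$, and let $d_q(k)=|k\times q|/|q|$ be the
distance from $k$ to the line $\RR q$. Then
\begin{align}
 M(k,p)=d_q(k)^2\cos^2\theta,\qquad d_q(k)=d_q(p),\qquad |\sin\theta|\leq\frac{|q|}{\max(|k|,|p|)} .
 \label{eq:geom}
\end{align}
Thus $M$ is symmetric and $M\leq\min(|k|,|p|)^2$. For each $k\neq0$ we have $M(k,\cdot)>0$ a.e. For even
$a,f\geq0$ set
\begin{align*}
 \ell_a(k)=\int M(k,p)a(k-p)\,dp\leq|k|^2\|a\|_{L^1},\qquad J[f](k)=\int M(k,p)f(k-p)f(p)\,dp,
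\end{align*}
so that $L[f]f=J[f]-\ell_ff$. If $f\in L^1\cap L^\infty$, then $J[f]$ is continuous away from the origin.
The Dirichlet form of $L[a]$ is $\EE_a=\int\EE_q\,a(q)\,dq$, where
\begin{align*}
 \EE_q(u,v)=\frac12\int M(k,k+q)\big(u(k+q)-u(k)\big)\big(v(k+q)-v(k)\big)\,dk .
\end{align*}
We abbreviate $\EE(u)=\EE(u,u)$. The size of $a$ at scale $R$ is measured by
\begin{align*}
 G_a(R)=\int\kappa_R(k)\,a(k)\,dk,\qquad \kappa_R(k)=\min(|k|,R)^2 .
\end{align*}
The same notation is used when $a$ is a measure. For $\psi\in C_c^\infty(\RR^2)$ the function
$q\mapsto\EE_q(\psi)$ is continuous for $q\neq0$, and $\EE_q(\psi)\leq C_\psi\kappa_1(q)$.

Since $a$ is even, $L[a]\varphi(k)=\int\Psi_\varphi(k,q)a(q)\,dq$ with
\begin{align*}
 \Psi_\varphi(k,q)=\frac12\sum_\pm M(k,k\pm q)\big(\varphi(k\pm q)-\varphi(k)\big).
\end{align*}
For $|k|\geq R/2$ we have
\begin{align}
 |\Psi_\varphi(k,q)|\leq C\,\frac{d_q(k)^2\kappa_R(q)}{R^2}
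 \Big(\|\varphi\|_{L^\infty}+R^2\sup_{|p-k|\leq R/4}|D^2\varphi(p)|\Big).
 \label{eq:Psi}
\end{align}
This is immediate for $|q|\geq R/4$. For $|q|<R/4$ it follows from Taylor's formula, because
$\cos^2\theta=1+O(|q|^2/R^2)$ by \eqref{eq:geom}. For $\varphi\in C_c^\infty$ the kernel $\Psi_\varphi$ is bounded, and
symmetry gives the weak form
\begin{align}
 \int\varphi\,L[a]f\,dk=\iint\Psi_\varphi(k,q)\,f(k)\,a(q)\,dk\,dq,\qquad a,f\in L^1 .
 \label{eq:weak}
\end{align}

If $e$ solves \eqref{eq:main} and $A,R>0$, then $A^{-1}R^3e(R\,\cdot)$ solves it with
\begin{align}
 \mbox{viscosity } \ \nu R/A\qquad\mbox{and source } \ A^{-2}R^2S(R\,\cdot).
 \label{eq:scaling}
\end{align}
The choice $A=\eps^{1/2}$, $R=k_f$ reduces us to the case
\begin{align*}
 \eps=1,\qquad k_f=1,\qquad k_d=1/\nu,
\end{align*}
which is assumed in all proofs. Positive constants $c,C$ depend only on the normalized source, and
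may change from line to line.

\subsection{Existence and Positivity of Steady States}

\begin{definition}
A {\em steady state} is an even function $0\leq e\in L^\infty(\RR^2)$ with $\int|k|^2e<\infty$ which
satisfies \eqref{eq:main} almost everywhere.
\end{definition}

A steady state is integrable, and $\int\ell_ee\leq\|e\|_{L^1}\int|k|^2e<\infty$. Hence for every $v\in L^\infty$
\begin{align}
 \EE_e(e,v)+\nu\int|k|^2ev=\int Sv .
 \label{eq:test}
\end{align}
The choice $v=1$ gives the energy balance
\begin{align}
 \nu\int|k|^2e=\eps .
 \label{eq:balance}
\end{align}

\begin{proposition}[\bf Existence]
\label{prop:exist}
For every $\nu>0$ there is a steady state.
\end{proposition}

\begin{proof}
Let $A=\nu^{-1}\|S/|k|^2\|_{L^\infty}$, and let $\mathcal K$ be the set of even functions with $0\leq a\leq A$ and
$\nu\int|k|^2a\leq1$. It is convex, and compact and metrizable in the weak topology of $L^2$. For
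$a\in\mathcal K$ the linear equation $\nu|k|^2f-L[a]f=S$ reads
\begin{align*}
 f(k)=\frac{S(k)+\int M(k,p)a(k-p)f(p)\,dp}{\ell_a(k)+\nu|k|^2}.
\end{align*}
The right side is an order preserving contraction of $L^\infty$, with constant
$\|a\|_{L^1}/(\|a\|_{L^1}+\nu)$. Its iterates $f_j$, starting from zero, are even, increasing in $j$ and
bounded by $A$. They satisfy
$\int(\ell_a+\nu|k|^2)f_{j+1}=1+\int\ell_af_j<\infty$, whence $\nu\int|k|^2f_{j+1}\leq1$. So the unique bounded
solution $f$ lies in $\mathcal K$.

If $a_n\rightharpoonup a$ and $f_n\rightharpoonup f$ in $\mathcal K$, then $f_n(k)a_n(q)\rightharpoonup f(k)a(q)$ in
$L^2(\RR^4)$. These products are tight in $L^1$, so we may pass to the limit in \eqref{eq:weak}. Thus
$a\mapsto f$ is weakly continuous, and the Schauder--Tychonoff theorem provides a fixed point.
\end{proof}

\begin{lemma}[\bf Spreading of positivity]
\label{lem:spread}
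Let $f\geq0$ be even, measurable and not a.e. zero. If $f>0$ a.e. on $\{J[f]>0\}$, then $J[f]>0$ everywhere
on $\RR^2\setminus\{0\}$. In particular steady states are positive a.e.
\end{lemma}

\begin{proof}
The set $O=\{k\neq0:J[f](k)>0\}$ equals $\{k\neq0:f*f(k)>0\}$. It is nonempty and symmetric, and it is open because $f*f$ is
lower semicontinuous. The hypothesis gives $O+O\subset O\cup\{0\}$, and $O+O$ is a neighborhood of the origin.
So $O\cup\{0\}$ is an open subgroup of $\RR^2$, and hence is all of $\RR^2$. For a steady state the
hypothesis holds because $(\ell_e+\nu|k|^2)e=S+J[e]$.
\end{proof}

\begin{lemma}[\bf Logarithmic inequality]
\label{lem:log}
For every steady state and every $\psi\in C_c^\infty(\RR^2)$,
\begin{align}
 \int\frac{S\psi^2}{e}
 +\frac12\iint M(k,p)\,e(k-p)\left(\psi(k)\sqrt{\frac{e(p)}{e(k)}}-\psi(p)\sqrt{\frac{e(k)}{e(p)}}\right)^2dk\,dp
 \leq\EE_e(\psi)+\nu\int|k|^2\psi^2 .
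 \label{eq:log}
\end{align}
\end{lemma}

\begin{proof}
Take $v=\psi^2/h$ in \eqref{eq:test}, with $h=e+\delta$. Writing arguments as subscripts,
\begin{align*}
 (h_p-h_k)\Big(\frac{\psi_p^2}{h_p}-\frac{\psi_k^2}{h_k}\Big)
 =(\psi_k-\psi_p)^2-\Big(\psi_k\sqrt{h_p/h_k}-\psi_p\sqrt{h_k/h_p}\Big)^2 .
\end{align*}
Now let $\delta\to0$ and use Fatou's lemma.
\end{proof}

\section{Uniform Bounds}
\label{sec:uniform}

Let $e$ be a steady state with $\nu\leq1$, and define
\begin{align*}
 X=X(e)=\max\Big(2,\ \sup_{R>0}\frac{G_e(R)}{R}\Big).
\end{align*}
This is finite, since $G_e(R)\leq\min(R^2\|e\|_{L^1},1/\nu)$. By definition
\begin{align}
 \int_{|k|\geq R}e\leq\frac XR,\qquad \int_{|k|\leq R}|k|^2e\leq XR\qquad\mbox{for all }R>0 .
 \label{eq:tails}
\end{align}

\begin{proposition}[\bf $\nu$-Independent bound]
\label{prop:uniform}
There is a constant $C$ such that $X(e)\leq C$ for every $\nu\in(0,1]$ and every steady state $e$.
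\end{proposition}

The preliminary estimates below lose powers of $X$. We write $A\prec B$ to mean $A\leq X^CB$. These
losses will enter the final argument only through $\log X$, and will be set against a gain of $X^{-2}$.

\subsection{The Flux Forces Transversality}

\begin{lemma}
\label{lem:directions}
There is a constant $N\geq1$ with the following property. For every unit vector $\omega$ and every
$1\leq r\leq X^{-N}/\nu$,
\begin{align*}
 \int_{Q(r,\omega)}e\geq\frac{X^{-N}}{r},\qquad\mbox{where}\quad
 Q(r,\omega)=\{q:\ |q\cdot\omega|\geq r,\ |q|\leq X^Nr\}.
\end{align*}
\end{lemma}

\begin{proof}
Fix a smooth function $\one_{B_1}\leq\varphi\leq\one_{B_2}$ and put $\varphi_R=\varphi(\cdot/R)$. Let $\alpha$ be the
angle between $k$ and $q$, so that $d_q(k)=|k||\sin\alpha|$. We claim that
\begin{align*}
 -\Psi_{\varphi_R}(k,q)\leq CR^{-2}\sin^2\alpha\ \kappa_R(k)\,\kappa_R(q).
\end{align*}
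For $|k|\geq2R$ the left side is nonpositive. For $R/2\leq|k|<2R$ use \eqref{eq:Psi}. For $|k|<R/2$ the left
side vanishes unless $|q|\geq R/2$, and then the claim follows from $M\leq d_q(k)^2$.

Test \eqref{eq:main} with $\varphi_R$, where $1\leq R\leq1/(8\nu X)$. Since $\int S\varphi_R=1$ and
$\nu\int|k|^2\varphi_Re\leq2\nu XR\leq1/2$, we obtain
\begin{align}
 cR^2\leq\iint\sin^2\alpha\ \kappa_R(k)\kappa_R(q)\,e(k)e(q)\,dk\,dq .
 \label{eq:flux:lower}
\end{align}
Let $0<\delta<1$ and $Q=\{\delta R\leq|q|\leq R/\delta,\ |q\cdot\omega|\geq\delta|q|\}$. By \eqref{eq:tails}, the
integral of $\kappa_Re$ outside the annulus $\delta R\leq|q|\leq R/\delta$ is at most $2\delta XR$. If $k$ and $q$ both
lie in this annulus and outside $Q$, then $|\sin\alpha|\leq2\delta$. Hence \eqref{eq:flux:lower} gives
\begin{align*}
 cR^2\leq(4\delta+4\delta^2)X^2R^2+2XR^3\int_Qe .
\end{align*}
Taking $\delta$ to be a small constant times $X^{-2}$, we find $\int_Qe\geq c/(XR)$. Finally choose
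$R=r/\delta^2$, and then $N$ large.
\end{proof}

\subsection{Bounds in the Forcing Range}

\begin{lemma}
\label{lem:sup}
There is a set $\Gamma\subset B_1$ with $|\Gamma|\geq\gamma$ on which $e\geq c/X$, where $\gamma>0$ depends only on $S$.
Moreover $\|e\|_{L^\infty}\leq CX$.
\end{lemma}

\begin{proof}
Taking $\psi=1$ on $B_1$ in \eqref{eq:log} gives $\int S/e\leq CX$. Choose $s>0$ with $2\gamma:=|\{S\geq s\}|>0$.
The first claim follows from Chebyshev's inequality.

Let $H=\|e\|_{L^\infty}$ and rewrite \eqref{eq:main} as
\begin{align*}
 \nu|k|^2e(k)+\int M(k,k-q)\,e(q)\big(H-e(k-q)\big)\,dq=S(k)+\ell_e(k)\big(H-e(k)\big).
\end{align*}
Choose points $k_j\neq0$ at which this holds and $e(k_j)\to H$. Since $\ell_e\leq|k|^2\|e\|_{L^1}$, the last term is
$o(|k_j|^2)$. Comparing with the first term shows that $k_j\in\supp S$ for large $j$. Therefore the integral is
at most $\|S\|_{L^\infty}+o(1)$.

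By compactness of $\supp S$ there is $\eta>0$ such that
$|\{q\in B_1:M(k,k-q)<\eta\}|\leq\gamma/4$ for all $k\in\supp S$. If $M(k,p)\geq\eta$ then $|p|^2\geq\eta$. By \eqref{eq:tails}
the set $\{|p|^2\geq\eta,\ e(p)>H/2\}$ has measure at most $2X/(H\sqrt\eta)$. Either this exceeds $\gamma/4$, and then
$H\leq CX$, or the integrand is at least $c\eta H/X$ on a subset of $\Gamma$ of measure $\gamma/2$. In the second
case $H\leq CX$ as well.
\end{proof}

\subsection{A Bracket Estimate}

Fix a smooth $0\leq\zeta\leq1$, equal to one on $\{1\leq|k|\leq2\}$ and supported in $\{1/2\leq|k|\leq3\}$.

\begin{lemma}[\bf Smoothing]
\label{lem:smooth}
There is a constant $N'$ with the following property. Let $R\leq1/\nu$ and $1\leq\rho\leq X^{-N'}R$. Let
$F:[0,\infty)\to[0,t]$ be nondecreasing and $1$-Lipschitz, with $F(0)=0$. Then $v=\zeta(\cdot/R)F(e)$ satisfies
\begin{align}
 \int_{|\xi|\geq1/\rho}|\widehat v(\xi)|^2\,d\xi\prec\Big(\frac\rho R\Big)^{1/3}\frac tR .
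 \label{eq:smooth}
\end{align}
\end{lemma}

\begin{proof}
Put $u=F(e)$, $N_1=N+5$ and $N'=3N_1$. By \eqref{eq:test},
\begin{align}
 \EE_e(u)\leq\EE_e(e,u)\leq t .
 \label{eq:level}
\end{align}

{\em Step 1: translations.} We show that for $1\leq d\leq X^{-N_1}R$ and $0<|q|\leq d$,
\begin{align}
 \|v(\cdot+q)-v\|_{L^2}^2\prec\frac{\EE_q(u)}{d^2}+\frac{d\,t}{R^2}.
 \label{eq:translate}
\end{align}
Consider $k$ with $R/2\leq|k|\leq3R$. All jumps used below have length at most $R/8$ and join points
of modulus at least $R/4$. So $\cos^2\theta\geq3/4$ for each of them, by \eqref{eq:geom}.

If $d_q(k)\geq d$, then $M(k,k+q)\geq3d^2/4$. The integral of $|u(k+q)-u(k)|^2$ over such $k$ is therefore at most
$Cd^{-2}\EE_q(u)$.

If $d_q(k)<d$, let $\omega$ be a unit normal to $q$, take $q'\in Q(3d,\omega)$, and use the path
\begin{align*}
 k\ \longrightarrow\ k+q'\ \longrightarrow\ k+q'+q\ \longrightarrow\ k+q .
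\end{align*}
Since $d_q(k+q')\geq2d$, the middle jump has $M\geq d^2$. The sine of the angle between $q$ and $q'$ is at
least $X^{-N}$. The points $k$ and $k+q$ lie within $d$ of the line $\RR q$, and their components along it are at least
$R/4$ in modulus. Hence their distance to $\RR q'$ is at least $X^{-N}R/4-d\geq X^{-N}R/8$, and the two outer
jumps have $M\geq cX^{-2N}R^2$. The integral of $|u(k+q)-u(k)|^2$ over these $k$ is thus at most
\begin{align*}
 Cd^{-2}\EE_q(u)+CX^{2N}R^{-2}\EE_{q'}(u).
\end{align*}
Average this over $q'\in Q(3d,\omega)$ with weight $e(q')$. By Lemma~\ref{lem:directions} and \eqref{eq:level}, the
average of $\EE_{q'}(u)$ is at most $3X^Nd\,t$.

It remains to account for the cutoff. Since $u^2\leq te$, it contributes at most
$C|q|^2R^{-2}\,t\int_{|k|\geq R/4}e\prec d\,t/R^2$. This proves \eqref{eq:translate}.

{\em Step 2: Fourier variables.} Let $1\leq r\leq\rho$ and $d=r^{1/3}R^{2/3}$, so that $X^Nr\leq d\leq X^{-N_1}R$.
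Integrate \eqref{eq:translate} against $e(q)$ over $r\leq|q|\leq X^Nr$. By \eqref{eq:level}, \eqref{eq:tails} and
Plancherel's theorem,
\begin{align*}
 \int|\widehat v(\xi)|^2\int_{r\leq|q|\leq X^Nr}|\exp(i\xi\cdot q)-1|^2e(q)\,dq\,d\xi
 \prec\frac t{d^2}+\frac{d\,t}{rR^2}=\frac2r\Big(\frac rR\Big)^{1/3}\frac tR .
\end{align*}
Suppose $X^{-N}/(2r)\leq|\xi|\leq X^{-N}/r$. For $q\in Q(r,\xi/|\xi|)$ we have $X^{-N}/2\leq|\xi\cdot q|\leq1$. By
Lemma~\ref{lem:directions} the inner integral is then at least $cX^{-3N}/r$. So the integral of $|\widehat v|^2$ over this
range of $\xi$ is $\prec(r/R)^{1/3}t/R$.

For $|\xi|\geq X^{-N}$ we take $d=R^{2/3}$ and integrate \eqref{eq:translate} over $q\in\Gamma$, where
$dq\leq CXe(q)\,dq$. For small $\eta>0$, the set of $q\in B_1$ for which $\xi\cdot q$ lies within $\eta\min(|\xi|,1)$ of $2\pi\mathbb Z$ has
measure at most $C\eta$. Hence $\int_\Gamma|\exp(i\xi\cdot q)-1|^2dq\geq c\min(|\xi|,1)^2$, and this range of $\xi$
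contributes $\prec R^{-1/3}t/R$. Summing over $r=2^j\leq\rho$ gives \eqref{eq:smooth}.
\end{proof}

\begin{lemma}[\bf High levels carry little energy]
\label{lem:levels}
For $0<R\leq1/\nu$ and $T\geq1$,
\begin{align*}
 \int_{R\leq|k|\leq2R}e\,\one_{\{e>TR^{-3}\}}\,dk\prec\frac{T^{-1/9}}R .
\end{align*}
\end{lemma}

\begin{proof}
Let $C_0X$ be the bound on $\|e\|_{L^\infty}$ from Lemma~\ref{lem:sup}. By \eqref{eq:tails} we may assume that
$T\geq2C_0X^{1+3N'}$. Let $\tau\geq T/2$ and $t=\tau R^{-3}$. If $t\geq C_0X$, the set $\{e>t\}$ is null. Otherwise
$\rho=R(C_0X/\tau)^{1/3}$ satisfies $1\leq\rho\leq X^{-N'}R$, and we apply Lemma~\ref{lem:smooth} with
$F(s)=\min((s-t)_+,t)$. Since $\|v\|_{L^1}\leq2X/R$,
\begin{align*}
 \int_{|\xi|\leq1/\rho}|\widehat v|^2\leq\frac{CX^2}{\rho^2R^2}\prec\tau^{-1/3}\frac tR,
 \qquad \int_{|\xi|\geq1/\rho}|\widehat v|^2\prec\tau^{-1/9}\frac tR .
\end{align*}
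On $\{R\leq|k|\leq2R,\ e>2t\}$ we have $v=t$, so this set has measure $\prec\tau^{-1/9}/(Rt)$. The part of the integral
on which $2t<e\leq4t$ is therefore $\prec\tau^{-1/9}/R$. Sum over $\tau=2^{j-1}T$, $j\geq0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:uniform}}

Suppose that $e_n$ are steady states with $\nu_n\leq1$ and $X_n=X(e_n)\to\infty$.

{\em Step 1: rescaling.} Choose $R_n$ with $G_{e_n}(R_n)\geq X_nR_n/2$. Since $G_{e_n}\leq1/\nu_n$, we have
$\nu_nR_n\leq2/X_n$. By \eqref{eq:scaling}, $f_n=X_n^{-1}R_n^3e_n(R_n\cdot)$ is a steady state with viscosity
$\widetilde\nu_n=\nu_nR_n/X_n\to0$, and with a source of total mass $X_n^{-2}$. It satisfies
\begin{align*}
 G_{f_n}(r)\leq r\quad\mbox{for all }r>0,\qquad G_{f_n}(1)\geq1/2 .
\end{align*}
Along a subsequence $f_n$ converges vaguely on $\RR^2\setminus\{0\}$ to an even measure $\mu$. The integral of
$\kappa_1f_n$ outside $\{\delta\leq|k|\leq1/\delta\}$ is at most $2\delta$. Therefore
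\begin{align}
 \int\phi f_n\to\int\phi\,d\mu\qquad\mbox{for all continuous $\phi$ on $\RR^2\setminus\{0\}$ with }|\phi|\leq C\kappa_1 .
 \label{eq:tight}
\end{align}
In particular $\mu\neq0$, and $G_\mu(r)\leq r$ for all $r$.

{\em Step 2: $\mu$ is supported on a line through the origin.} Let $T_n=X_n^{C_*}$ and $u_n=\min(f_n,T_n)$. We apply
Lemma~\ref{lem:levels} to $e_n$ with $R=2^jR_n$ for each fixed $j\in\mathbb Z$, which is allowed because $\nu_nR_n\to0$.
If $C_*$ is a sufficiently large constant, it shows that $f_n-u_n\to0$ in $L^1_{loc}(\RR^2\setminus\{0\})$. Thus $u_n$ also
converges vaguely to $\mu$.

Test the equation for $f_n$ with $\log(1+u_n)$. Since $|\log a-\log b|\geq|a-b|/\max(a,b)$,
\begin{align}
 \iint M(k,k+q)f_n(q)\frac{|u_n(k+q)-u_n(k)|^2}{1+u_n(k+q)+u_n(k)}\,dk\,dq\leq\frac{2\log(1+T_n)}{X_n^2}\to0 .
 \label{eq:entropy}
\end{align}
Let $\mathcal O$ be the open set of pairs $(k,q)$ with $k\times q\neq0$ and $k\cdot(k+q)\neq0$. On it $M(k,k+q)$ is
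continuous and positive. For $\phi\in C_c(\mathcal O)$, the Cauchy--Schwarz inequality and \eqref{eq:entropy} give
$\iint\phi\,f_n(q)(u_n(k+q)-u_n(k))\to0$. In the limit,
\begin{align}
 \iint\phi(k-q,q)\,\mu(dk)\mu(dq)=\iint\phi(k,q)\,\mu(dk)\mu(dq).
 \label{eq:invariance}
\end{align}

Suppose that $k_0,q_0\in\supp\mu$ are linearly independent. As $\mu$ is even, we may assume $k_0\cdot q_0\geq0$.
Choose a continuous compactly supported $\phi_0\geq0$, positive at $(k_0,q_0)$, on whose support $k\times q\neq0$ and
$k\cdot q\geq-\frac12\min(|k|,|q|)^2$. There we have $(k+jq)\cdot(k+(j+1)q)>0$ for all $j\geq0$. So
$\phi_j(k,q)=\phi_0(k-jq,q)$ belongs to $C_c(\mathcal O)$ for every $j\geq0$. By \eqref{eq:invariance}, the integral of $\phi_j$
against $\mu\otimes\mu$ is a positive number independent of $j$. But $|k|\to\infty$ uniformly on $\supp\phi_j$ as
$j\to\infty$, whereas $\mu(\{|k|\geq r\})\leq1/r$. This is a contradiction.

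{\em Step 3: a line is impossible.} After a rotation, $\mu$ is supported on $\{k_2=0\}$. Fix an even, nonzero function
$0\leq\eta\in C_c^\infty(\RR)$ supported in $\{1\leq|k_2|\leq2\}$. Let $\psi(k)=\chi(k_1)\eta(k_2)$, where
$0\leq\chi\in C_c^\infty(\RR)$. Apply \eqref{eq:log} to $f_n$, and keep only the pairs with one point in the strip
$U=\{|p_2|<1\}$, where $\psi$ vanishes:
\begin{align*}
 \EE_{f_n}(\psi)+\widetilde\nu_n\int|k|^2\psi^2\geq\int_Uf_n(p)\int M(k,p)\,\psi(k)^2\,\frac{f_n(p-k)}{f_n(k)}\,dk\,dp .
\end{align*}
The substitution $k\mapsto p-k$ inverts the ratio. Averaging the two resulting expressions, and using the
inequality between the arithmetic and geometric means, we bound the inner integral from below by
\begin{align*}
 \Lambda_\chi(p)=\int\sqrt{M(k,p)M(p-k,p)}\ \psi(k)\,\psi(p-k)\,dk .
\end{align*}
This function does not depend on $n$, and it is continuous on $U\setminus\{0\}$. Letting $n\to\infty$ and using
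\eqref{eq:tight}, we obtain
\begin{align}
 \int\Lambda_\chi\,d\mu\leq\EE_\mu(\psi).
 \label{eq:stability}
\end{align}
For $q=(s,0)$ we have $M(k,k+q)\leq k_2^2$, and so $\EE_q(\psi)\leq C\|\chi(\cdot+s)-\chi\|_{L^2}^2$. Hence
\begin{align*}
 \EE_\mu(\psi)\leq C\int|\widehat\chi(\xi)|^2\,\xi^2\,G_\mu(1/|\xi|)\,d\xi\leq C\int|\xi|\,|\widehat\chi(\xi)|^2\,d\xi .
\end{align*}
Fix $\chi_0\in C_c^\infty(\RR)$ with $\one_{[-1,1]}\leq\chi_0\leq1$, and take
$\chi_j(x)=j^{-1}\sum_{i=1}^j\chi_0(2^{-j-i}x)$. The $\dot H^{1/2}$ inner product of the $i$th and $l$th summands is
$O(2^{-|i-l|})$. So for $\chi=\chi_j$ the right side of \eqref{eq:stability} is $O(1/j)$. On the other hand $\chi_j\to1$
pointwise, and Fatou's lemma gives
\begin{align*}
 \liminf_{j\to\infty}\int\Lambda_{\chi_j}\,d\mu\geq\iint\sqrt{M(k,p)M(p-k,p)}\ \eta(k_2)^2\,dk\,\mu(dp)>0 .
\end{align*}
This contradicts \eqref{eq:stability} and completes the proof. \qed

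\section{The Kolmogorov--Zakharov Spectrum}
\label{sec:KZ}

\begin{theorem}[\bf Two-sided pointwise bounds]
\label{thm:KZ}
There are constants $c,C>0$, depending only on the normalized source $\eps^{-1}k_f^2S(k_f\,\cdot)$, such that
whenever $k_d\geq k_f$, every steady state of \eqref{eq:main} satisfies
\begin{align}
 e(k)&\leq C\eps^{1/2}(k_f+|k|)^{-3}&&\mbox{for a.e. }k\in\RR^2,\label{eq:upper}\\
 e(k)&\geq c\,\eps^{1/2}(k_f+|k|)^{-3}&&\mbox{for a.e. $k$ with }|k|\leq\max(k_f,c\,k_d).\label{eq:lower}
\end{align}
\end{theorem}

\begin{remark}[\bf Scope]
We do not prove that $|k|^3e(k)$ converges to the KZ constant of \cite{GNNP00}, nor that steady states are
unique or attracting. Imbalanced forcing, for which the spectra are expected to depend on the dissipation scale
\cite{LG03}, is not treated.
\end{remark}

By Proposition~\ref{prop:uniform}, the relation $\prec$ now means $\leq C$. Lemma~\ref{lem:sup} and
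\eqref{eq:tails} give
\begin{align}
 \|e\|_{L^\infty}+\|e\|_{L^1}\leq C,\qquad G_e(R)\leq CR .
 \label{eq:apriori}
\end{align}
Moreover there are constants $c_0,K$ such that for each $1\leq r\leq c_0/\nu$ there is a set $\Gamma_r$ with
\begin{align}
 \Gamma_r\subset\{r\leq|q|\leq Kr\},\qquad|\Gamma_r|\geq cr^2,\qquad e\geq cr^{-3}\ \mbox{ on }\Gamma_r .
 \label{eq:thick}
\end{align}
Indeed, by Lemma~\ref{lem:directions} this annulus carries energy at least $c/r$. For a large constant $T$, at most a
quarter of that amount lies where $e>Tr^{-3}$, by Lemma~\ref{lem:levels}, and at most a quarter lies where
$e<T^{-1}r^{-3}$.

\subsection{The Upper Bound}

Let $w(k)=(1+|k|^2)^{-3/2}$. For $\delta>0$ put $H=\esssup e/(w+\delta)<\infty$ and $b=H(w+\delta)$. It suffices to
bound $H$ independently of $\delta$. Choose $k$ at which \eqref{eq:main} holds and $e(k)/b(k)$ is so close to one that
\begin{align*}
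 e(k)\geq b(k)/2,\qquad 0\leq\|e\|_{L^1}\big(b(k)-e(k)\big)\leq\nu e(k)/2 .
\end{align*}
Set $R=|k|$, and let $\sigma\in(0,1/4)$ be a small constant to be fixed below. If $R\leq1/\sigma$, then
$H\leq2e(k)/w(k)\leq C\sigma^{-3}$ by \eqref{eq:apriori}. So we assume $R>1/\sigma$, and then $S(k)=0$.

Define $w_R(p)=(1+\max(|p|,R/2)^2)^{-3/2}$ and $g=H(w_R+\delta)-e\one_{\{|p|\geq R/2\}}\geq0$. Then
$e=H(w_R+\delta)-g+e\one_{B_{R/2}}$, and \eqref{eq:main} at the point $k$ becomes
\begin{align*}
 \nu R^2e(k)+\int M(k,k-q)e(q)g(k-q)\,dq
 =HL[e]w_R(k)+\ell_e(k)g(k)+\int_{B_{R/2}}M(k,p)e(k-p)e(p)\,dp .
\end{align*}
By \eqref{eq:Psi} and \eqref{eq:apriori}, the first term on the right is at most $CHR^{-2}\leq CRb(k)$. The second is at
most $\nu R^2e(k)/2$. In the third we have $e(k-p)\leq8b(k)$ and $M\leq|p|^2$, so it is at most $CRb(k)$. Therefore
\begin{align}
 \frac14\nu R^2b(k)+\int M(k,k-q)\,e(q)\,g(k-q)\,dq\leq C_1R\,b(k).
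 \label{eq:touch}
\end{align}
In particular $R\leq4C_1/\nu$. If $\sigma$ is small, then $r=\sigma R$ satisfies $1\leq r\leq c_0/\nu$ and $Kr\leq R/4$.

Remove from $\Gamma_r$ those $q$ for which $d_q(k)\leq\eta R$. They lie in a double sector, and they have measure at most
$|\Gamma_r|/4$ if $\eta$ is a small constant, independent of $\sigma$. Remove also those $q$ for which $e(k-q)>b(k)/4$. By
\eqref{eq:tails} they have measure at most $C/(Rb(k))\leq CR^2/H$. This is at most $|\Gamma_r|/4$ unless
$H\leq C\sigma^{-2}$.

For the remaining $q$ we have $M(k,k-q)\geq cR^2$ and $b(k-q)\geq b(k)/2$, so that $g(k-q)\geq b(k)/4$. By
\eqref{eq:thick}, the integral in \eqref{eq:touch} is then at least
\begin{align*}
 cR^2\cdot r^{-3}\cdot r^2\cdot b(k)=c\,\sigma^{-1}R\,b(k).
\end{align*}
For $\sigma<c/C_1$ this contradicts \eqref{eq:touch}. Hence $H\leq C\sigma^{-3}$ in all cases, which proves
\eqref{eq:upper}.

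\subsection{The Lower Bound}

{\em Bounded wavenumbers.} By \eqref{eq:main} and \eqref{eq:apriori}, $e\geq c_1|k|^{-2}(S+J[e])$. Define
$h_0=0$ and $h_{j+1}=c_1|k|^{-2}(S+J[h_j])$. These functions are bounded and compactly supported, they increase with
$j$, and they do not depend on $e$ or $\nu$. By induction $e\geq h_j$. Their limit satisfies the hypothesis of
Lemma~\ref{lem:spread}, so the increasing open sets $\{J[h_j]>0\}$ cover $\RR^2\setminus\{0\}$. Thus $e$ is bounded below on
each compact annulus, by a constant depending only on the annulus and on $S$. For $|k|\leq1/2$ we have
$J[e](k)\geq c\int_{1\leq|p|\leq2}M(k,p)\,dp\geq c|k|^2$. So $e$ is bounded below near the origin too.

{\em Large wavenumbers.} If \eqref{eq:lower} fails, there are steady states $e_n$ and scales $R_n\to\infty$, with
$\nu_nR_n\to0$, such that the functions $f_n=R_n^3e_n(R_n\cdot)$ satisfy
\begin{align}
 \essinf_{1\leq|k|\leq2}f_n\to0 .
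 \label{eq:contra}
\end{align}
They solve $\nu_nR_n|k|^2f_n=L[f_n]f_n$ for $|k|>1/R_n$, and they obey $G_{f_n}(r)\leq Cr$ and $f_n\leq C|k|^{-3}$.

Apply Lemma~\ref{lem:smooth} to $e_n$ with $R=2^jR_n$ and $F(s)=\min(s,t)$, where $t=CR^{-3}$ exceeds $e_n$ on the
support of the cutoff. After rescaling we find, for every fixed $j\in\mathbb Z$ and every small $\rho>0$,
\begin{align*}
 \limsup_{n\to\infty}\int_{|\xi|\geq1/\rho}\big|\big(\zeta(2^{-j}\cdot)f_n\big)^{\wedge}(\xi)\big|^2d\xi\leq C_j\,\rho^{1/3}.
\end{align*}
Hence a subsequence of $f_n$ converges strongly in $L^2_{loc}(\RR^2\setminus\{0\})$ to an even function $f\geq0$. By
\eqref{eq:thick}, $f\neq0$. We claim that
\begin{align}
 J[f](k_0)>0\quad\Longrightarrow\quad f_n\geq\delta\ \mbox{ a.e. near $k_0$, for some $\delta>0$ and all large $n$}.
 \label{eq:claim}
\end{align}

To prove this, choose a compact annulus $A\subset\RR^2\setminus\{0\}$ with $J[f\one_A](k_0)>0$. By continuity and
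strong convergence, there are $\beta>0$ and a closed ball $B\subset\RR^2\setminus\{0\}$ centered at $k_0$ such that
$J[f_n\one_A]\geq\beta$ on $B$ for all large $n$. Let $0\leq\varphi\leq1$ be smooth, supported in $B$ and equal to one near $k_0$.

Fix a large $n$, and suppose that $m=\essinf(f_n-\delta\varphi)<0$. Then $g=f_n-\delta\varphi-m$ satisfies $g\geq0$ and $g\geq f_n-\delta$.
Choose points $k_i\in B$ at which the equation holds, $f_n(k_i)\leq\delta$ and $g(k_i)\to0$. At these points
\begin{align*}
 C\delta\geq L[f_n]f_n(k_i)=\delta L[f_n]\varphi(k_i)+\int M(k_i,p)f_n(k_i-p)g(p)\,dp-\ell_{f_n}(k_i)g(k_i).
\end{align*}
The first term on the right is $O(\delta)$ by \eqref{eq:Psi}. Restricting the integral to $p\in A$ and $k_i-p\in A$ shows that it is at least
$\beta-C\delta$. The last term tends to zero as $i\to\infty$. Thus $\beta\leq C\delta$, where $C$ depends on $A$, $B$ and $\varphi$
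but not on $n$. This is false for small $\delta$. Hence $f_n\geq\delta\varphi$, which proves \eqref{eq:claim}.

By \eqref{eq:claim}, $f>0$ a.e. on $\{J[f]>0\}$. Lemma~\ref{lem:spread} gives $J[f]>0$ on all of
$\RR^2\setminus\{0\}$. Covering $\{1\leq|k|\leq2\}$ by finitely many of the neighborhoods in \eqref{eq:claim}, we contradict
\eqref{eq:contra}. The proof of Theorem~\ref{thm:KZ} is complete. \qed

\section{Dissipation Anomaly in the Inviscid Limit}
\label{sec:anomaly}

\begin{theorem}
\label{thm:anomaly}
Fix $S$. For each $\nu\leq\eps^{1/2}/k_f$ let $e^\nu$ be any steady state of \eqref{eq:main}.
\begin{itemize}
\item[(i)] (Dissipation anomaly) The dissipation rate is comparable to $k_f^2$ times the square of the energy, uniformly in $\nu$:
\begin{align*}
 c\,k_f^2\Big(\int e^\nu\Big)^2\leq\nu\int|k|^2e^\nu=\eps\leq C\,k_f^2\Big(\int e^\nu\Big)^2 .
\end{align*}
\item[(ii)] (Constant flux) For every $R\geq k_f$ we have $0\leq\eps-\Pi_R(e^\nu)\leq C\eps R/k_d$.
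\item[(iii)] (Inviscid limit) Every sequence $\nu_n\to0$ has a subsequence along which $e^{\nu_n}$ converges weakly in $L^1$
to a solution $\bar e$ of
\begin{align*}
 -L[\bar e]\bar e=S\qquad\mbox{a.e. in }\RR^2,
\end{align*}
in which the gain and loss integrals converge absolutely. This solution satisfies
\begin{align*}
 c\,\eps^{1/2}(k_f+|k|)^{-3}\leq\bar e(k)\leq C\eps^{1/2}(k_f+|k|)^{-3}\qquad\mbox{for a.e. }k\in\RR^2,
\end{align*}
and $\Pi_R(\bar e)=\eps$ for all $R\geq k_f$.
\end{itemize}
\end{theorem}

\begin{proof}
We use the normalized variables. Theorem~\ref{thm:KZ} gives $c\leq\int e^\nu\leq C$, and (i) follows from
\eqref{eq:balance}. Integrating \eqref{eq:main} over $B_R$ gives $1-\Pi_R(e^\nu)=\nu\int_{B_R}|k|^2e^\nu$. This lies in
$[0,C\nu R]$ by \eqref{eq:upper}, which proves (ii).

By \eqref{eq:upper} the functions $e^\nu$ have a common bounded and integrable majorant. So a subsequence converges
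weakly in $L^1$ and $L^2$ to an even function $\bar e$, which inherits both bounds of Theorem~\ref{thm:KZ}. The products
$e^{\nu_n}(k)e^{\nu_n}(q)$ converge weakly in $L^1(\RR^4)$. For $\varphi\in C_c^\infty$ we may therefore pass to the limit in
\eqref{eq:weak}, while $\nu_n\int|k|^2e^{\nu_n}\varphi\to0$. Thus $-L[\bar e]\bar e=S$ in the sense of distributions. Both
$J[\bar e]$ and $\ell_{\bar e}\bar e$ are bounded by $|k|^2\|\bar e\|_{L^1}\|\bar e\|_{L^\infty}$, so the equation holds a.e. Integrating it
over $B_R$ with $R\geq1$ gives $\Pi_R(\bar e)=1$.
\end{proof}

\end{document}
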